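# Deterministic Sorting of Wide Words in O(n log log log n) Time, and Subset Sampling with Floating-Point Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a word RAM with word length $w\ge\log^{2+\varepsilon}n$, we sort $n$ words deterministically in $O(n\log\log\log n)$ time and linear space. The time is linear for keys of $O(w/\log\log n)$ bits. For polylogarithmic word lengths in this range, the best deterministic time had been $O(n\log\log n)$ since 1995. We also prove the converse of a reduction of Gan, Umboh, Wang, Wirth and Zhang: dynamic parameterized subset sampling with floating-point weights is no harder than integer sorting.

## 1. Introduction

### Previous results

In *dynamic parameterized subset sampling* (DPSS), items $x$ with weights $v(x)$ are inserted and deleted. Let $W$ be the total weight. A query $(\alpha,\beta)$ returns each item independently with probability
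$$p_x=\min\{1,\ v(x)/(\alpha W+\beta)\}.$$
Put $\mu=\sum_xp_x$. For integer weights, Gan et al. [9] achieve linear space, $O(1)$ update time and $O(1+\mu)$ expected query time. They show that the same bounds for floating-point weights would give linear-time integer sorting, and they give no algorithm for that case. The exact floating-point sampler of [10] solves a related problem with a bounded exponent range.

The best known bounds for sorting $n$ keys of $w$ bits are as follows.

* **Randomized.** Han and Thorup [13] achieve $O(n\sqrt{\log\log n})$ expected time. The signature sort of Andersson, Hagerup, Nilsson and Raman [3] takes linear expected time for $w\ge\log^{2+\varepsilon}n$. Belazzougui, Brodal and Nielsen [4] extend this to $w=\Omega(\log^2n\log\log n)$.
* **Deterministic.** Time $O(n\log\log n)$ was obtained in [3] with superlinear space, and by Han [12] in linear space. The splitting lemma of [13], combined with fusion trees [8], gives $O(n\log(2+\log n/\log w))$. This is still of order $n\log\log n$ whenever $w\le2^{(\log n)^{0.99}}$. Packed sorting [2] takes linear time if the keys are shorter than a word by a factor of roughly $\log n$.

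### New results

Write $\log^+z=\max\{0,\log_2z\}$.

**Theorem 1.** Fix $\varepsilon>0$ and let $w\ge\log^{2+\varepsilon}n$. Then $n$ integers of $\ell\le w$ bits can be sorted deterministically in $O(n)$ space and worst-case time
$$O\!\left(n+n\log^+\!\Big(\frac{\ell}{w}\log\log n\Big)\right).$$
This is always $O(n\log\log\log n)$, and it is $O(n)$ for $\ell=O(w/\log\log n)$.

The theorem covers every word length covered by signature sort. By Thorup's deterministic reduction [17], it also gives priority queues with $O(\log\log\log n)$ worst-case time per operation for these word lengths.

**Theorem 2.** Suppose up to $n$ words can be sorted in linear space and $S(n)\ge1$ time per key, with $S$ nondecreasing. Then DPSS with floating-point weights has an exact solution with $O(n)$ space, $O(1+\mu)$ expected query time and $O(S(n))$ amortized update time. Updates are deterministic if the sorting algorithm is. Otherwise the update bound holds in expectation.

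Together with the reduction in [9], this shows that the best expected amortized update time compatible with optimal queries equals the expected per-key cost of sorting, up to constants. The resulting amortized update bounds are:

* $O(\sqrt{\log\log n})$ expected, for every $w$;
* $O(1)$ expected, for $w=\Omega(\log^2n\log\log n)$;
* $O(\log\log\log n)$ deterministic, for $w\ge\log^{2+\varepsilon}n$.

Linear-time sorting for all word lengths remains open. We do not improve the randomized sorting bounds.

### The idea behind Theorem 1

Signature sort cuts keys into fields and hashes the fields at random. We instead scan the input and grow a small trie of frequent prefixes. Our hash function must distinguish only the nodes of this trie, so there is time to construct it deterministically. Other keys may collide freely, because one full comparison per key corrects the search.

The difficulty is that the trie and the hash function keep changing, while packed searches are cheap only in large batches. We handle this in two ways.

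1. **Search late.** Delayed searches suffice to find frequent *whole strings* in linear time. Equal strings have equal signatures, so we can notice when many copies are waiting.
2. **Search early.** Searches made in advance find all frequent *prefixes*. They need a transposed copy of the keys, which costs $O(1+(\ell/w)\log\log n)$ per key.

With $O(\log\log\log n)$ rounds of the first method, we shorten the keys by a factor of $\log\log n$. The second method then finishes in linear time.

We borrow blind trie search [1, 7], deterministic hashing by selecting positions of an error-correcting code [11], layered rebuilding [5], and binary search on prefix lengths [14].

## 2. Model and word-level tools

The RAM has addition, subtraction, multiplication, division, comparisons, shifts and Boolean operations. As usual for fusion trees, $O(1)$ constants depending only on $w$ are available. Numbers of $O(w)$ bits are handled in constant time, and we also call them words. We use three known facts, all deterministic.

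* **(F)** The most significant set bit of a word can be found in $O(1)$ time [8]. A set of $w^{O(1)}$ words supports insertion, deletion, predecessor, rank and select in $O(1)$ time and linear space [16].
* **(P)** If $q$ records fit in a word, two sorted words can be merged in $O(\log q)$ time and one word can be sorted in $O(\log^2q)$ time, by simulating bitonic networks [2].
* **(B)** Any fixed permutation of $q$ equal blocks of a word can be applied in $O(\log q)$ time, by simulating a Beneš network [15].

The masks for (P) and (B) take $q^{O(1)}$ time to prepare.

**Parameters.** Assume $\varepsilon\le1$ and that $n$ is large. Choose powers of two $\lambda,t$ with
$$\log n\le\lambda<2\log n,\qquad \lambda^{\varepsilon/6}\le t<2\lambda^{\varepsilon/6},$$
and put
$$M=\lambda^2t^5,\qquad b=\lceil w/M\rceil .$$
Then $M\le w$, $\log M=\Theta(\log\log n)$ and $2^b\ge M^3$. A *digit* has $b$ bits, so $O(M)$ digits fit in a word.

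We work with strings of $a\le2M$ digits, where $a$ is a power of two. They are *short* if $a\le\lambda t^2$, and *long* otherwise. A long string is cut into $k$ equal *fields*, where $k$ is a power of two and $2\le k\le t$. Prefixes always consist of whole fields, and $|y|$ is the number of fields of $y$.

For an instance of $m=O(n)$ strings, put
$$R=\lceil m^{1/t}\rceil,\qquad Z=RM^c .$$
Below, $\mathrm{poly}(M)$ denotes a polynomial that does not depend on $c$. The integer constant $c$ is chosen so that $M^c$ dominates all these polynomials. Until Section 6 we assume $m\ge M^{2c}$, so $Z\le m$.

A *record* has $O(\lambda t^2)$ digits. Arrays of records are packed, with $\Theta(\lambda t^3)$ records per word.

**Lemma 3.** An array of $s=O(n)$ records can be sorted by any fixed component in time $O(s/t^2+\mathrm{poly}(M))$.

*Proof.* Copy that component to the front of each record by masks and shifts. Mergesort using (P) takes $O(\lceil s/(\lambda t^3)\rceil\,\lambda\log M)$ time, and $\log M\le t$. ∎

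**Lemma 4.** After $\mathrm{poly}(M)$ preprocessing, fields have an encoding as sequences of two-digit *columns* with these properties.

1. All fields of an $a$-digit string can be encoded in $O(1)$ total time, into $4a$ digits.
2. Given a set $F$ of $n^{O(1)}$ field values, we can find $O(\lambda)$ columns that distinguish all members of $F$, in time $(1+|F|)\,\mathrm{poly}(M)$.

*Proof.* Let a field have $2d$ digits. Take a prime $2d<p\le4d$ and a primitive root $\zeta$ modulo $p$. Let $g\in\mathbb Z[X]$ have coefficients in $[0,p)$ and satisfy
$$g\equiv\prod_{i=1}^d(X-\zeta^i)\pmod p.$$
The even and odd digits of a field define integer polynomials $u_0,u_1$ of degree less than $d$. Its columns are the $4d$ coefficients of $u_0g$ and $u_1g$, computed over $\mathbb Z$. Each is less than $dp2^b\le2^{2b}$.

To encode a string, keep the digits of one parity in the fields of one parity, align them by a shift, and multiply by $g(2^{2b})$. Each polynomial product occupies two field widths, so there are no overlaps or carries. Four such multiplications prove (1).

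Now let $u\ne0$ be an integer polynomial of degree less than $d$. Divide it by the largest power of $p$ that divides all its coefficients. Then $ug$ is nonzero modulo $p$, has degree less than $p-1$, and vanishes at $\zeta,\dots,\zeta^d$. By the Vandermonde determinant, it has more than $d$ nonzero coefficients. Hence distinct fields differ in more than a quarter of their columns.

So some column distinguishes a quarter of the pairs of $F$ that are not yet distinguished. We find one by trying every column and counting the colliding pairs with a comparison sort. After $O(\lambda)$ such steps no pair remains. ∎

Our column sets $C$ consist of at most $t$ disjoint *groups* of $O(\lambda)$ columns. The *$C$-signature* of a string or prefix lists these columns for each of its fields. We reserve a fixed, zero-padded slot for each pair (field, group). A signature therefore fits in a record. Passing to fewer fields or fewer groups is a masking operation.

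**Lemma 5.** The $C$-signatures of $s$ strings can be written to a packed array in time $O(s+\mathrm{poly}(M))$.

*Proof.* View each encoding as a word with $8M$ digit positions. We need the same $\sigma=O(\lambda t^2)$ positions from each one. We collect these digits from $\log M$ strings into one initially zero word. At most a $1/\lambda$ fraction of that word is ever occupied.

By averaging, some cyclic rotation sends at most $\sigma/\lambda$ of the next string's wanted digits to occupied positions. Copy the other digits using this rotation and a mask. Repeat once for the remaining digits. At most $\sigma/\lambda^2<1$ digits are then left, so each string costs $O(1)$.

One application of (B) arranges the collected digits into $\log M$ records, in $O(\log M)$ time. The rotations and masks do not depend on the strings and are prepared once. ∎

## 3. Searching a growing trie

A *trie* $H$ is a prefix-closed set of prefixes, called *nodes*. Its root is the empty prefix. Each node stores its string, its depth, and the identifiers of its ancestors.

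The *exit* of a string $x\notin H$ is its shortest prefix outside $H$. We represent it by its parent's identifier and its last field. A string $x\in H$ has no exit.

A column set $C$ *separates* $H$ if distinct nodes of equal depth have different $C$-signatures. A string $x$ *matches* a node $y$ under $C$ if its first $|y|$ fields have the same $C$-signature as $y$.

Consider tries and column sets
$$\{\text{root}\}=H_0\subseteq H_1\subseteq\dots\subseteq H_h=H,\qquad C_1\subseteq\dots\subseteq C_h,$$
where $C_j$ separates $H_j$. Call $L_j=H_j\setminus H_{j-1}$ a *layer*. Take the largest $j$ such that $x$ matches a node of $L_j$ under $C_j$. The deepest such node of $L_j$ is the *candidate* of $x$. If no layer has a match, the candidate is the root.

**Lemma 6.** Given the candidate $y$ of $x$, we can find the exit of $x$ from $H$, or decide that $x\in H$, in $O(1)$ time.

*Proof.* Let $z$ be the longest prefix of $x$ in $H$. We claim that $z$ is a prefix of $y$. This is clear if $z$ is the root, so let $z\in L_i$.

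Since $x$ matches $z$, we have $y\in L_j$ for some $j\ge i$. Both nodes lie in $H_j$, and $x$ matches both under $C_j$. Their prefixes of length $\min(|y|,|z|)$ thus have equal signatures, and are equal by separation. If $y$ were a proper prefix of $z$, then $y\in H_i$ and so $j=i$. This contradicts the choice of $y$ as the deepest match in its layer.

Hence $z$ is the longest common prefix of $x$ and $y$. An XOR and (F) give its length, and $y$ stores its identifier. ∎

**Lemma 7.**

1. Given the packed $C_j$-signatures of $s=O(n)$ strings, their deepest matches in $L_j$ can be found in time $O(s/t+(1+|L_j|)\,\mathrm{poly}(M))$.
2. The exits of $m$ strings from any trie $H$ with $O(n)$ nodes can be found in time $O(m+|H|\,\mathrm{poly}(M))$.

*Proof.* For $i=1,\dots,k$, sort the records by the signature of their first $i$ fields. For each node of depth $i$ in $L_j$, find its run of matching records by binary search. Write its identifier into that run, a word at a time. For fixed $i$ these runs are disjoint. Finally restore the order by sorting on an attached index. This uses $O(t)$ sorts, so Lemma 3 gives (1).

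For (2), use a single layer. Choose columns distinguishing all fields that occur in $H$, and apply Lemma 5, part (1) and Lemma 6. ∎

**Epochs.** Our tries start as $\{\text{root}\}$ and grow during $T\le2m/Z$ *ticks*. Each tick inserts at most one node. Regard the ticks as the first $T$ leaves of a complete $R$-ary tree of height $t$; note that $T<R^t$. Each vertex of this tree is an interval of ticks, called an *epoch*. We will use the following observation.

> **(E)** At the start of a tick, the earlier ticks are partitioned by fewer than $tR$ completed epochs whose parents have not ended.

Let $H(I)$ be the trie at the start of epoch $I$. If $I'$ is the parent of $I$, put $L(I)=H(I)\setminus H(I')$. On each level, a node belongs to $L(I)$ for fewer than $R$ epochs $I$. Summing over all nonroot epochs that begin gives
$$\sum_I(1+|L(I)|)\,\mathrm{poly}(M)\le 2tRT\,\mathrm{poly}(M)=O(m).\tag{1}$$

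**Lemma 8.** At the start of each nonroot epoch $I$, we can add one group of columns to $C(I')$ to obtain a set $C(I)$ that separates $H(I)$. The total time and space are $O(m)$.

*Proof.* The root epoch uses no columns. Every other running epoch $J$ keeps $L(J)$ sorted by depth and $C(J)$-signature.

Take each $y\in L(I)$ and each nonroot proper ancestor $J$ of $I$. Search $L(J)$ for a node with the same depth and $C(J)$-signature as $y$. There is at most one. Let $F$ contain all fields of the nodes found and of the nodes of $L(I)$. Then $|F|\le t(t+1)|L(I)|$. Add those columns given by Lemma 4 for $F$ that are not already present.

Consider two distinct nodes of equal depth. If both lie in $H(I')$, they were already separated. If both lie in $L(I)$, their fields are in $F$. Otherwise one lies in $L(I)$ and the other in some $L(J)$. Then either $C(J)$ separates them, or the search found the second node and the fields of both are in $F$. So $C(I)$ separates $H(I)$. The cost is bounded by (1). ∎

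At any tick, the running epochs therefore supply layers to which Lemmas 6 and 7 apply.

## 4. Finding frequent strings in linear time

**Lemma 9 (the detector).** There is a number $\Delta=RZt^{O(1)}$ and a deterministic online algorithm with the following behavior. It receives at most $m$ strings of $a\le2M$ digits, and after each one it may report some received strings.

1. It reports at most $m/Z$ strings, each at most once.
2. Whenever it is ready for another input, every string received at least $\Delta$ times has been reported.
3. Its total time and space are $O(m)$.

*Proof.* The inputs are collected into *batches* of $Z$ strings.

**Short strings.** Each completed batch is one tick. When an epoch ends, sort its strings by Lemma 3. Find the runs of length at least $Z$ by probing every $Z$-th record and using binary search. Report their values, using a balanced search tree to avoid repeated reports.

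Each reported string has $Z$ copies, which gives property 1. By (E), an unreported string has fewer than $(tR+1)Z$ copies, counting the unfinished batch. Each string is sorted at most $t$ times, so the cost is $O(m)$.

**Long strings.** Use $k=t$ fields and grow a trie $H$ as in Lemma 8. An exit fits in $2a/t$ digits. By induction we have an *inner detector* for that length, with the same $m$ and some threshold $\Delta'$. Its reports are placed in a queue. There are two kinds of tick.

* While the queue is nonempty, a tick removes one exit from it and inserts that prefix into $H$. We accept further input only when the queue is empty.
* When a batch is complete, a tick computes its signatures under the current column set, by Lemma 5. Each signature, together with the index of its string, becomes a *pending* record.

The candidate and the exit of an input always refer to the trie and the layers **at the tick of its own batch**. To *resolve* a record whose candidate is known, apply Lemma 6 and feed its exit, if there is one, to the inner detector.

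When epochs end, handle them from the leaf upward. For each such epoch $I$, process its pending records as follows.

* **(a)** Search $L(I)$ under $C(I)$ by Lemma 7(1). Resolve every record that has a match.
* **(b)** Sort the remaining records by $C(I)$-signature. For each run of at least $Z$ equal signatures, search the layers of the ancestors of $I$ once, in $\mathrm{poly}(M)$ time. This gives the common candidate of the run. Resolve all its records.
* **(c)** Pass the remaining records to the parent of $I$.

A record meets its layers from newest to oldest, so step (a) finds its candidate. In step (b), the records of a run have failed to match in all newer layers. They agree on $C(J)\subseteq C(I)$ for every ancestor $J$, so they do have the same candidate.

We report a string when it is inserted into $H$ as a node of depth $t$.

*Properties 1 and 3.* Each input is resolved at most once. So the inner detector receives at most $m$ strings and reports at most $m/Z$ distinct exits. The parent of each is already in $H$. This proves property 1 and shows that $T\le2m/Z$.

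Creating a record and resolving it cost $O(1)$, apart from the inner detector. The record also costs $O(1/t)$ in each of at most $t$ epochs. Step (b) resolves at most $m/Z$ runs in total. The remaining work is bounded by (1). The total is $O(m)$ plus the cost of the inner detector.

*Property 2.* Suppose $x$ has not been reported, so $x\notin H$. Every copy of $x$ in a completed batch has an exit, which is one of the $t$ nonempty prefixes of $x$. Fix such a prefix $q$, and consider the last batch containing a copy of $x$ with exit $q$.

When the tick of this batch starts, the queue is empty and $q\notin H$. So the inner detector has received $q$ fewer than $\Delta'$ times. By step (b), each epoch in (E) has left fewer than $Z$ copies of $x$ pending. The batch itself holds at most $Z$ copies. Hence fewer than $\Delta'+tRZ+Z$ copies of $x$ have exit $q$.

Summing over $q$ and adding the unfinished batch, $x$ has fewer than
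$$t(\Delta'+tRZ+Z)+Z$$
copies.

Each level of the induction divides the length by $t/2$. There are thus $O(1/\varepsilon)$ levels, which gives total cost $O(m)$ and a threshold $\Delta=RZt^{O(1)}$ valid for all lengths. ∎

## 5. Finding frequent prefixes

Put $G=t(\Delta+Z)+Z$. Given $m$ long strings of $a\le M$ digits, call a trie *good* if

* it has at most $1+t^2m/Z$ nodes, and
* it contains every prefix shared by more than $G$ of the strings, counted with multiplicity.

**Lemma 10.** With $k$ fields, a good trie can be built in $O(m\log k)$ time and $O(m)$ space.

*Proof.* Start with $H=\{\text{root}\}$ and perform a round for each $s=k,k/2,\dots,1$.

In round $s$, compute all exits from $H$ by Lemma 7(2). For each string outside $H$, take its shortest prefix outside $H$ whose length is divisible by $s$. Feed this prefix, padded and tagged with its length, to a detector created for this round. At the end of the round, add all reported prefixes and their ancestors to $H$.

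Each round adds at most $km/Z$ nodes, so $|H|\le1+t^2m/Z$. Each round therefore takes $O(m)$ time.

Call a prefix *frequent* if at least $\Delta$ strings share it. We claim that after round $s$, the trie contains every frequent prefix whose length is divisible by $s$.

Let $q$ be such a prefix that is missing when the round starts. Its prefix of length $|q|-s$ is already in $H$. Indeed, for $s=k$ that prefix is the root. For $s<k$, induction shows that $|q|$ is an odd multiple of $s$, so that prefix is frequent and has length divisible by $2s$. Hence every string beginning with $q$ feeds $q$ to the detector, which reports it.

The claim for $s=1$ proves the lemma. ∎

**Lemma 11.** If $a\le M/\log M$, a good trie with $k=t$ fields can be built in $O(m)$ time and space.

*Proof.* Divide the strings into batches of $Z$, ignoring fewer than $Z$ leftover strings.

**Transposition.** Encode the strings by Lemma 4 and divide each batch into blocks of $M$ strings. A block is an $M\times4a$ matrix of digits, which we pack into $4a$ words of $M$ digits.

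Transposing this matrix permutes the $O(\log M)$ bits of each digit's address. Exchanging two address bits costs $O(1)$ masks and shifts per word. So transposition costs $O(a\log M)=O(M)$ per block, and $O(m)$ in total.

Each word now holds one digit position of all $M$ encodings. To obtain their $C$-signatures for any $C$, fetch the $O(\lambda t^2)$ relevant words, pad with zero words, and transpose back. This costs $O(\lambda t^2\log M)=O(M/t)$. Thus **a new signature costs only $O(1/t)$ per string**.

**Growing the trie.** Grow $H$ as in Lemma 8, with a detector for exits whose reports enter a queue. If the queue is nonempty, a tick removes one exit and inserts it into $H$. Otherwise a tick takes the next batch, computes its exits from the current $H$, and feeds them to the detector. Stop when both the batches and the queue are exhausted. There are $T\le2m/Z$ ticks.

**Computing candidates in advance.** When an epoch of length $R^i$ begins, define its *window* to be the next $R^i$ unprocessed batches, or all of them if fewer remain. A tick consumes at most one batch, so a child's window lies inside its parent's window.

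Each running epoch keeps its own packed array of candidates for its window. In the root epoch, all candidates are the root node. When another epoch $I$ begins, copy the relevant part of its parent's array. Compute the $C(I)$-signatures of its window and search $L(I)$ by Lemma 7(1). Wherever there is a match, replace the candidate by the deepest match.

At a leaf, this yields the candidates of the next batch for the current trie. Lemma 6 then gives each exit in $O(1)$ time.

On one level of the epoch tree, the windows of completed epochs have total size at most $TZ$. At most one further window exists, of size at most $m$. So the windows on all $t$ levels have total size at most $3tm$. At $O(1/t)$ per string they cost $O(m)$. The remaining work is bounded by (1) and Lemma 9.

**The trie is good.** It has at most $1+m/Z$ nodes. Fix a prefix $q$. Before the last batch in which $q$ occurs as an exit, the detector has received $q$ fewer than $\Delta$ times. So $q$ occurs as an exit at most $\Delta+Z$ times.

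If $q$ is outside the final trie, every processed string beginning with $q$ had one of the at most $t$ nonempty prefixes of $q$ as its exit. Including the leftover strings, at most $t(\Delta+Z)+Z=G$ strings begin with $q$. ∎

## 6. Proof of Theorem 1

Since $G=RZt^{O(1)}$, there is a constant $c'\ge c$ such that
$$G\le m^{2/t}M^{c'}.\tag{2}$$
The following procedure returns the sorting permutation of $m$ strings of $a\le M$ digits. The parameters $\lambda,t,M,b$ stay fixed throughout the recursion.

1. If $m\le M^{2c'}$, append indices and sort using (F). Otherwise, if the strings are short, sort using Lemma 3. Either case takes $O(m)$ time and ends the call.
2. Build a good trie $H$. If $a\le M/\log M$, use Lemma 11 with $k=t$. Otherwise use Lemma 10, with $k$ the least power of two that is at least $a\log M/M$. In that case $2\le k\le2\log M\le t$.
3. Compute all exits by Lemma 7(2). Recursively sort the last fields of all exits and of all nonroot nodes. These are at most $2m$ strings of $a/k$ digits.
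4. Distribute this sorted list stably by parent node, and group the strings that have equal exits. Attach each string that lies in $H$ to its own node. A depth-first traversal of $H$ now lists all these groups in lexicographic order.
5. Recursively sort each group with a common exit. An exit lies outside $H$, so each such group has at most $G$ strings. The other groups consist of equal strings.

The procedure is correct because the exits and the full-length nodes form a prefix-free set, and every string begins with exactly one of them.

Consider a chain of recursive calls. After one call from step 3 we have $a\le M/\log M$, and each further such call divides $a$ by $t$. So the chain has $O(1/\varepsilon)$ calls from step 3. Each increases $\log m$ by at most one.

By (2),
$$\log G\le\max\{(4/t)\log m,\ 2c'\log M\}.$$
So a call from step 5 either is a base case or divides $\log m$ by at least $t/4$. The chain has $O(1/\varepsilon)$ of these as well.

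The recursion therefore has constant depth. The total size of the instances grows by a factor of at most three per level, so it is $O(n)$. Apart from its recursive calls, an instance takes $O(m)$ space and time
$$O\big(m+m\log^+(a\log M/M)\big).$$
Initially $a\le\max\{1,2\ell M/w\}$, and $a$ never increases. Since $\log M=\Theta(\log\log n)$, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

A floating-point weight is $u2^e$, where $u\ge1$ and $e$ are integers of $O(w)$ bits. Items of weight zero can be ignored. The parameters $\alpha,\beta$ may be zero or quotients of such numbers, with $D=\alpha W+\beta>0$. Deletions receive a pointer to the item. Queries may draw a uniformly random word in $O(1)$ time.

We use [9, Theorem 1.1] as a black box, called the *integer structure*. For $O(w)$-bit integer weights and rational parameters, it has linear space, $O(1)$ deterministic update time and $O(1+\mu)$ expected query time.

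One subroutine of that structure needs a small repair. For $np<1$, the truncated-geometric generator in [9] returns the first accepted index of a scan, which favors small indices. Instead, draw $i\in\{1,\dots,n\}$ uniformly and accept it with probability $(1-p)^{i-1}\ge1/e$, repeating until acceptance. The test takes $O(1)$ expected time with a bounded geometric variate [6].

Choose $B=\Theta(w)$ so that all mantissas and the number of items are less than $2^{B/2}$. The *scale* of $u2^e$ is $g=\lfloor e/B\rfloor$. The weight is then $u'2^{gB}$ for an integer $1\le u'<2^{3B/2}$.

A *piece* is a nonempty set of items of one scale. It is stored in an integer structure with the weights $u'$, together with their sum. Let $\nu(\gamma)$ be the number of distinct scales present that are at least $\gamma$.

**Lemma 12.** A partition of the items into pieces can be maintained in linear space and $O(S(n))$ amortized time per update. The largest scale is available in $O(1)$ time, and the pieces of scale at least $\gamma$ can be listed in $O(1+\nu(\gamma))$ time.

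*Proof.* We adapt the levels and buffers of Thorup [17]. By global rebuilding, assume an upper bound $N=\Theta(n+2)$ on the number of items. Put $\phi=\lceil\log N\rceil$.

**Structure.** The range of scales is partitioned into intervals, called *cells*, which are linked in descending order. Each cell uses (F) to store fewer than $2\phi$ pieces, of distinct scales. To *settle* an item in its cell, add it to the piece of its scale, creating the piece if necessary. A cell that reaches $2\phi$ pieces is split into two cells of $\phi$ pieces.

We also use (F) to store thresholds $\tau_0\ge\dots\ge\tau_\phi=-\infty$, each the lower endpoint of a cell. Initially there are no items and all thresholds are $-\infty$.

A new item of scale $g\ge\tau_0$ is settled immediately. If $\tau_j\le g<\tau_{j-1}$, it becomes a singleton piece in *buffer* $j$. A deletion removes the item from its piece and discards the piece if it becomes empty.

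**Cleanup.** After every $\phi$ updates, let $i\le\phi-1$ be largest such that $2^i\phi$ divides the number of updates. Then do the following.

1. Sort buffers $1,\dots,i+1$ by scale. Settle their items in one pass over the cells above $\tau_{i+1}$.
2. Among these cells, merge neighbors while some two have at most $\phi$ pieces together.
3. For each $j\le i$, reset $\tau_j$ to the highest cell boundary with at least $8\cdot2^j\phi$ pieces above it, or to $-\infty$ if there is none.

**Invariants.** At all times,
$$\nu(\tau_j)\le11\cdot2^j\phi,\qquad\text{and}\qquad\nu(\tau_j)\ge7\cdot2^j\phi\ \text{ if }\tau_j>-\infty.\tag{3}$$
Indeed, a finite $\tau_{i+1}$ has at least $14\cdot2^i\phi$ scales above it. So the new thresholds lie at or above $\tau_{i+1}$, where all items are settled and pieces have distinct scales. A reset overshoots its target by less than $2\phi$, and at most $2^j\phi$ updates occur before the next reset. For $j=\phi$, use $N\le2^\phi$.

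After a cleanup, step 2 and (3) leave $O(2^j)$ cells above $\tau_j$ for each $j\le i+1$. The cells between $\tau_j$ and $\tau_{j-1}$ are split or merged only in cleanups with $i\ge j-1$. Only $O(1)$ splits occur above $\tau_0$ between cleanups. Hence there are always $O(2^j)$ cells above $\tau_j$. Also, buffer $j$ holds at most $2^{j-1}\phi$ items.

**Listing.** If $\gamma\ge\tau_0$, read the $O(1)$ top cells in descending order until passing $\gamma$. These cells also contain the largest scale. If $\tau_j\le\gamma<\tau_{j-1}$, scan the cells above $\tau_j$ and buffers $1,\dots,j$. This costs $O(2^j\phi)$, which is $O(\nu(\gamma))$ by (3).

**Update cost.** Between rebuildings each item is sorted at most once. Apart from sorting, settling, splits and merges, a cleanup costs $O(\phi+2^i)$. Per update this is
$$O\Big(1+\sum_{i<\phi}\frac{2^i}{2^i\phi}\Big)=O(1).$$
The sum over cells of $\max\{0,\text{size}-\phi\}$ rises by at most one per settled item and falls by $\phi$ per split. Merges do not increase it. So there are $O(1/\phi)$ splits per update, and no more merges than splits. Each costs $O(\phi)$. ∎

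**Approximating $D$.** Let $g^*$ be the largest scale, so that $W\ge2^{g^*B}$. The items of scale less than $g^*-j$ have total weight less than $2^{(g^*-j+1)B}$. Lemma 12 lists all other pieces in $O(j)$ time. Adding their stored sums approximates $W$ with relative error at most $2^{(1-j)B}$.

All terms of $D$ are nonnegative. So floating-point arithmetic gives $D$ with relative error $2^{-j}$ in $j^{O(1)}$ time.

**Proposing items.** Choose an integer $\theta$ with $D/4\le2^\theta\le D$. Put
$$q_x=\min\{1,v(x)/2^\theta\},\qquad\gamma=\lfloor\theta/B\rfloor-1.$$
Then $p_x\le q_x\le4p_x$. List the pieces of scale at least $\gamma$.

* If a piece has $gB\ge\theta$, all its items have $q_x=1$. Propose them all.
* Every other listed piece has one of at most two scales. Query its integer structure with the $O(w)$-bit parameters $(0,2^{\theta-gB})$. This proposes each of its items with probability $q_x$.
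* An item of scale less than $\gamma$ has $q_x<2^{-B/2}\le1/n$. We keep one more integer structure, holding all $n$ items with unit weights. Query it with $(1,0)$ and propose the returned items of scale less than $\gamma$. Each is proposed with probability $1/n$.

We have $\nu(\gamma)\le2+4\mu$, so all of this takes $O(1+\mu)$ expected time. Every item is proposed independently, with a known probability $r_x\ge p_x$, and $\sum_xr_x\le1+4\mu$.

**Exact thinning.** Keep each proposed item independently with probability $p_x/r_x$. This number can be computed to absolute error $2^{-j}$ in $j^{O(1)}$ time. As in [6], compare it with a uniform real whose bits are generated on demand. The comparison is still undecided at precision $j$ with probability $O(2^{-j})$. Each coin is therefore exact, and takes $O(1)$ expected time and scratch space.

Each item is returned independently with probability exactly $p_x$. This proves Theorem 2. ∎
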